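\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\MH}{\mathcal M_{Higgs}}
\newcommand{\MB}{\mathcal M_{B}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title[Differential transcendence of the non-abelian Hodge correspondence]{Differential transcendence of the non-abelian Hodge correspondence and of Hitchin's metric}
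\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The non-abelian Hodge correspondence and Hitchin's hyper-K\"ahler metric are defined through solutions of the self-duality equations, and no closed formula is known for either of them. In this paper we determine all algebraic differential equations which they satisfy on a very general Riemann surface. For the metric, these are exactly the equations shared by all Feix--Kaledin metrics on cotangent bundles. The result covers compact surfaces of genus at least two in every rank and degree, and the $4$-punctured sphere in rank two for all admissible parabolic weights except those with flat moduli space. It follows that in no coordinate system can the metric be written as a finite expression in algebraic functions, theta functions, multiple polylogarithms or Painlev\'e transcendents. We deduce the same for the very general Ricci-flat metric on a K3 surface. The proofs are based on the dynamics of Dehn twists on the character variety.
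\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a Riemann surface. Hitchin's self-duality equations \cite{Hi} for a special unitary connection $\nabla$ and a trace-free Higgs field $\Phi$ on $\Sigma$ are
\begin{equation}\label{SD}
\bar\partial^\nabla\Phi=0\quad\text{and}\quad F^\nabla+[\Phi,\Phi^*]=0.
\end{equation}
A solution determines both a Higgs bundle $(\bar\partial^\nabla,\Phi)$ and a flat connection $\nabla+\Phi+\Phi^*$. By \cite{Hi,Do,Co,Si1} this gives a real analytic diffeomorphism
\[\Psi\colon\MH\longrightarrow\MB\]
from the moduli space of stable Higgs bundles to the character variety of irreducible representations, the non-abelian Hodge correspondence. The complex structures $I$ of $\MH$ and $J$ of $\MB$ belong to a hyper-K\"ahler metric $g$, Hitchin's metric. For $\Phi=0$ the map $\Psi$ restricts to the correspondence $\psi\colon\cN\to\cU$ of Narasimhan, Seshadri and Mehta \cite{NS,MS} between stable bundles and irreducible unitary representations.

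Both moduli spaces are algebraic varieties, but $\Psi$ and $g$ are only defined by solving \eqref{SD}. Much work has gone into making them explicit. Gaiotto, Moore and Neitzke \cite{GMN} proposed an integral equation for large Higgs fields. Heller, Heller and Traizet \cite{HHT} used loop group methods on the $4$-punctured sphere with small parabolic weight $t$. They expanded the rescaled metric in a series in $t$, whose first term is the Eguchi--Hanson metric and whose coefficients involve multiple polylogarithms. This was extended to more punctures in \cite{HHM}, and the limit was also studied in \cite{FY}. These descriptions are all infinite processes. Many other hyper-K\"ahler metrics, such as the Eguchi--Hanson, Taub--NUT and Atiyah--Hitchin metrics, have finite formulas, and one would like to know whether Hitchin's metric has one too.

The classical way to make this question precise is the following. An analytic function is \emph{differentially algebraic} if the field generated by the function and all its partial derivatives has finite transcendence degree over $\C$. This class contains algebraic functions, exponentials, abelian integrals, theta functions, multiple polylogarithms, and the solutions of any fixed algebraic ordinary differential equation, such as a Painlev\'e equation. It is closed under the field operations, composition, differentiation, integration of closed $1$-forms and passing to implicit functions.

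In this paper we show that $g$ and $\Psi$ are as far from this class as hyper-K\"ahler geometry allows. We consider the following two cases.
\begin{itemize}
\item[(A)] $\Sigma$ is compact of genus at least $2$ with a marked point $p$. The bundles have rank $n\geq2$ and determinant $\mathcal O(dp)$ for an arbitrary $d\in\Z$.
\item[(B)] $\Sigma$ is $\C P^1$ with four punctures and $n=2$. The Higgs fields are strongly parabolic with weights $\pm\alpha_j$, where $\alpha\in(0,\tfrac12)^4$. We assume that stable parabolic bundles exist and that $\alpha\neq(\tfrac14,\tfrac14,\tfrac14,\tfrac14)$.
\end{itemize}
Case (B) contains all weights $t\in(0,\tfrac14)$ of \cite{HHT}. For the excluded weights the moduli space is flat. We fix $(n,d)$ or $\alpha$, and say that a statement holds for \emph{very general} $\Sigma$ if it holds outside a countable union of proper real analytic subsets of Teichm\"uller space.

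\begin{theorem}\label{thm:curv}
Let $\Sigma$ be very general, and let $\Rm$ be the curvature tensor of Hitchin's metric. Then the functions
\[R_j=|\nabla_g^j\Rm|^2,\qquad j=0,1,2,\dots\]
are algebraically independent on every open subset of $\MH$. In particular, there is no real analytic chart in which all coefficients of the metric are differentially algebraic.
\end{theorem}

This is a consequence of a description of all differential equations satisfied by $g$. Let $m=\dim_\C\cN$. By \emph{algebraic coordinates} we mean rational functions $x=(x_1,\dots,x_m)$ on $\cN$ which are local coordinates at a general point. With the dual fibre coordinates $\xi$ they give coordinates on the open subset $T^*\cN\subset\MH$. An \emph{algebraic differential equation} for some functions of $(x,\xi)$ is a polynomial relation, with arbitrary complex coefficients, between $x,\bar x,\xi,\bar\xi$, the functions and their partial derivatives.

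Feix \cite{Fe} and Kaledin \cite{Ka} attach to every real analytic K\"ahler potential $K(x,\bar x)$ a circle invariant hyper-K\"ahler metric $g_K$ near the zero section of the cotangent bundle. Hitchin's metric is $g_K$ for a potential $K$ of the Narasimhan--Seshadri metric $g|_{\cN}$.

\begin{theorem}\label{thm:metric}
Let $\Sigma$ be very general, and let $K$ be a local K\"ahler potential of the Narasimhan--Seshadri metric. Then the functions
\[x_i,\quad \bar x_i,\quad K_{\beta\bar\beta'}=\partial_x^{\beta}\partial_{\bar x}^{\beta'}K\qquad(\beta\neq0,\ \beta'\neq0)\]
are algebraically independent over $\C$. The coefficients of Hitchin's metric satisfy an algebraic differential equation if and only if those of every Feix--Kaledin metric do.
\end{theorem}

There is a parallel statement for the correspondence itself. Let $\Omega$ be Goldman's symplectic form on $\MB$. We call a real analytic map $\psi'$ from an open subset of $\C^m$ to $\cU$ \emph{adapted} if $\psi'^*\Omega$ is a K\"ahler form. Such a map extends uniquely to a germ $\Psi'$ along the zero section of the cotangent bundle, with values in $\MB$, which is holomorphic for the complex structure $J$ of the Feix--Kaledin metric of $\psi'^*\Omega$. For $\psi'=\psi$ this extension is $\Psi$. An equation for a map to $\MB$ means an equation for its compositions with trace functions and their complex conjugates.

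\begin{theorem}\label{thm:NAH}
Let $\Sigma$ be very general.
\begin{enumerate}
\item An algebraic differential equation holds for $\psi$ if and only if it holds for every adapted map $\psi'$.
\item If $f$ is a non-constant polynomial in traces on $\MB$, then the function $f\circ\psi$ satisfies no non-zero algebraic differential equation at all.
\item An algebraic differential equation holds for $\Psi$ if and only if it holds for the extension $\Psi'$ of every adapted map.
\end{enumerate}
\end{theorem}

For generic weights the spaces in case (B) are ALG gravitational instantons \cite{FMSW}, and these occur as bubbles of K3 surfaces \cite{CVZ1,CVZ2}. The conclusion of Theorem \ref{thm:curv} passes from the bubble to the compact manifold. This bears on the search for an explicit K3 metric, see for example \cite{KTZ}.

\begin{theorem}\label{thm:K3}
For a very general Ricci-flat K\"ahler metric on a K3 surface the functions $|\nabla_g^j\Rm|^2$, $j\geq0$, are algebraically independent. In particular, the metric is not differentially algebraic in any real analytic chart.
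\end{theorem}

The idea of the proof comes from Deligne's construction of the twistor space, which glues data on $\Sigma$ and on $\overline\Sigma$ along the character variety. A differential equation of bounded complexity which exists for all $\Sigma$ continues to exist when the two surfaces are moved independently. It therefore survives when one side of the gluing is composed with a mapping class. High powers of a Dehn twist let us replace mapping classes by Hamiltonian flows, and these flows generate all jets of symplectic maps. No family of equations of bounded complexity can account for all of them.

The closest earlier work known to us is that of Cantat and Loray \cite{CL}, who used the mapping class group action and Cartan's classification of pseudogroups to prove the irreducibility of Painlev\'e VI. Their exceptional parameters, for which the character variety is the Cayley cubic, are also the exception in case (B). Approximating twist flows by Dehn twists is the method of the ergodicity proofs of Goldman and Xia \cite{GX}, see also \cite{PX}. The questions go back to H\"older \cite{Ho} and Ostrowski \cite{Os}. A different kind of transcendence, the non-algebraicity of the twistor space as a complex space, is studied by Huang \cite{Hu}.

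Our argument does not exhibit a single surface for which the theorems hold. It would be interesting to know whether the exceptional set is empty.

The paper is organized as follows. Section \ref{pre} recalls the moduli spaces and Goldman's twist flows. In Section \ref{sec:algebra} we show that the twist Hamiltonians generate all jets of functions at a generic point. In Section \ref{sec:equations} we use this to find all differential equations satisfied by the algebraic coordinates of $\cN$, viewed as functions on the character variety. Theorems \ref{thm:curv}, \ref{thm:metric} and \ref{thm:NAH} are deduced in Section \ref{sec:metric}, and Theorem \ref{thm:K3} in Section \ref{sec:K3}.

\section{Preliminaries}\label{pre}

\subsection{The moduli spaces}
Let $S$ be the oriented surface underlying $\Sigma$, with the marked points removed. Then $\MB$ is the space of conjugacy classes of irreducible representations $\pi_1(S)\to\SL(n,\C)$ with the following local monodromies. In case (A) the local monodromy is $e^{2\pi id/n}\,\mathrm{Id}$. In case (B) the local monodromies have traces $s_j=2\cos(2\pi\alpha_j)$.

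The space $\MB$ is a smooth irreducible variety of dimension $2m$ with an algebraic symplectic form $\Omega$ \cite{AB,Go1,BG}. The unitary representations form a connected real form $\cU\subset\MB$. We identify real analytic functions on $\cU$ with their holomorphic extensions.

Let $\cT$ be the Teichm\"uller space of $S$. For $\tau\in\cT$ the map $\psi_\tau\colon\cN_\tau\to\cU$ is a real analytic diffeomorphism. After a constant rescaling of $\Omega$, the form $\psi_\tau^*\Omega$ is the K\"ahler form of $g|_{\cN_\tau}$.

Hitchin's metric is real analytic and $\MH$ is connected. On $T^*\cN_\tau$ the holomorphic symplectic form for $I$ is a constant multiple of the canonical one, and $g$ is invariant under rotation of the fibres. See \cite{Hi}, and \cite{Ko} for case (B).

\subsection{Algebraic coordinates in families}\label{ssec:coord}
Choose a subgroup $\Gamma$ of finite index in the pure mapping class group such that $\cT/\Gamma$ is a fine moduli space. In case (A) the $\cN_\tau$ are the fibres of an algebraic family over $\cT/\Gamma$ \cite{Si2}. We choose $m$ rational functions on its total space which restrict to algebraic coordinates on the fibres over a dense Zariski open set. Let $\cT^\circ\subset\cT$ be the preimage of this set. In case (B) a general stable parabolic bundle is holomorphically trivial. We take the cross-ratio of its four parabolic lines as coordinate, and put $\cT^\circ=\cT$.

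Composing with $\psi_\tau^{-1}$ gives, for $\tau\in\cT^\circ$, a map $x_\tau$ from a dense open subset of $\cU$ to $\C^m$. It has the following properties.
\begin{itemize}
\item[(i)] The map $(\tau,\rho)\mapsto x_\tau(\rho)$ extends meromorphically to a neighbourhood of $\cT\times\cU$ in $\cT\times\MB$. Indeed, the (parabolic) bundle underlying a flat connection depends holomorphically on $(\tau,\rho)$, and stability is an open condition.
\item[(ii)] For $\gamma\in\Gamma$ we have $x_{\gamma\tau}=x_\tau\circ\gamma^{-1}$, because $\tau$ and $\gamma\tau$ define the same point of $\cT/\Gamma$.
\item[(iii)] The components of $x_\tau$ Poisson commute, and so do those of $\bar x_\tau$, because $\psi_\tau^*\Omega$ has type $(1,1)$.
\end{itemize}

\subsection{Twist flows}\label{ssec:twist}
We call a simple closed curve $c\subset S$ \emph{essential} if it is non-separating in case (A), and if it separates the punctures into two pairs in case (B). Near a point of $\cU$ where $\rho(c)$ has distinct eigenvalues, write these as $e^{i\theta^c_1},\dots,e^{i\theta^c_n}$. The $\theta^c_j$ are real analytic, and we choose them with sum zero. Let $P_j$ be the eigenprojections. For $v\in\C^n$ with $\sum v_j=0$ put
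\[\theta^c_v=\sum_jv_j\theta^c_j\quad\text{and}\quad Q^c=\tfrac12\sum_j(\theta^c_j)^2.\]

We use the following results of Goldman \cite{Go2}, ignoring a universal non-zero constant in the Poisson bracket. The functions $\theta^c_v$ Poisson commute, and the time one flow of $\theta^c_v$ is the twist along $c$ by $s=\exp(i\sum v_jP_j)$. In case (A) it replaces $\rho(b)$ by $\rho(b)s$ for a loop $b$ meeting $c$ once, at the base point, and does not change the representation on $S\setminus c$. In case (B) it conjugates the representation on one side of $c$ by $s$.

For real $v$ these flows define an action $(s,\rho)\mapsto s\cdot\rho$ of the diagonal torus $T\subset\SU(n)$. The Dehn twist $D_c$, with a suitable direction, satisfies
\begin{equation}\label{eq:dehn}
D_c^k(\rho)=\exp\big(ik\,\theta^c(\rho)\big)\cdot\rho,\qquad k\in\Z,
\end{equation}
where $\theta^c=\mathrm{diag}(\theta^c_1,\dots,\theta^c_n)$. Thus $D_c^k$ is the time $k$ flow of $Q^c$.

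In case (A), let $a$ and $b$ meet exactly once, with eigenprojections $P_i$ and $\Pi_j$. Differentiating the eigenvalues of $\rho(b)s$ gives
\begin{equation}\label{eq:bracket}
\{\theta^a_i,\theta^b_j\}=\tr(P_i\Pi_j)-\tfrac1n.
\end{equation}

\section{The Poisson algebra of the twist Hamiltonians}\label{sec:algebra}

A point $\rho_0\in\cU$ is called \emph{generic} if it avoids a countable union of proper real analytic subsets, which will be clear from the proofs. In particular, every essential curve has distinct eigenvalues at $\rho_0$. Let $\fg$ be the Lie algebra of holomorphic function germs at $\rho_0$ generated under the Poisson bracket by the constants and by all $\theta^c_v$ and $Q^c$, for $c$ essential.

\begin{proposition}\label{pro:dense}
If $\rho_0$ is generic, then for every $k$ each $k$-jet of a function at $\rho_0$ is the jet of an element of $\fg$.
\end{proposition}

Put $E=T^*_{\rho_0}\MB$. Let $\fg_k\subset\Sym^kE$ consist of the terms of degree $k$ of those elements of $\fg$ which vanish to order at least $k$. For the constant Poisson bracket on $\Sym E$ we have $\{\fg_k,\fg_l\}\subset\fg_{k+l-2}$. We must show $\fg_k=\Sym^kE$ for all $k$.

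Let $E_c\subset E$ be spanned by the $d\theta^c_j$. Then $E_c\subset\fg_1$. The function $\frac12\sum_j(\theta^c_j-\theta^c_j(\rho_0))^2$ lies in $\fg$, and so
\[q_c:=\tfrac12\sum_j(d\theta^c_j)^2\in\fg_2.\]

\subsection{A lemma on matrices}
Let $T_\C\subset\SL(n,\C)$ be the diagonal torus. Let $V$ be the vector space with generators $e_1,\dots,e_n$ and the relation $\sum e_i=0$. Fix $B\in\SL(n,\C)$. For $s\in T_\C$ such that $Bs$ has distinct eigenvalues, let $C_{ij}(s)$ be the $i$-th diagonal entry of the $j$-th eigenprojection of $Bs$. Define
\[\Lambda(s)=\sum_j\Big(\sum_iC_{ij}(s)e_i\Big)^2\in\Sym^2V.\]
This does not depend on the order of the eigenvalues and is a rational function of $s$.

\begin{lemma}\label{lem:matrix}
The following holds for all $B$ in a non-empty Zariski open set.
\begin{enumerate}
\item Let $\dot B$ be a first order variation of the matrix $B$ under which the characteristic polynomial of $Bs$ is stationary for all $s\in T_\C$. Then $\dot B=[w,B]$ for a diagonal matrix $w$.
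\item The function $\Lambda$ is not constant. Its values, together with $\sum e_i^2$, span $\Sym^2V$.
\item The map $e_j\mapsto\sum_iC_{ij}(\mathrm{Id})e_i$ is an automorphism of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is an infinitesimal form of a theorem of Loewy \cite{Lo}. The hypothesis says that all principal minors of $B$ are stationary. Put $Z_{ijk}=B_{ij}B_{jk}B_{ki}$. The minors of size at most three show that $B_{ii}$, $B_{ij}B_{ji}$ and $Z_{ijk}+Z_{ikj}$ are stationary, and hence so is $Z_{ijk}Z_{ikj}$. Assume that all entries of $B$ are non-zero and that $Z_{ijk}\neq Z_{ikj}$ for distinct $i,j,k$. Then each $Z_{ijk}$ is stationary. Thus $u_{ij}=\dot B_{ij}/B_{ij}$ is antisymmetric and satisfies $u_{ij}+u_{jk}+u_{ki}=0$, which gives $u_{ij}=w_i-w_j$.

The conditions in (2) and (3) are Zariski open, so one example suffices for each. For (3) take $B$ diagonal with distinct eigenvalues. For (2) take $B=\exp(\varepsilon X)$, where $X$ is trace-free with non-zero off-diagonal entries. For $s$ with distinct entries and $i\neq j$, first order perturbation of the left and right eigenvectors gives
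\[C_{ij}(s)=\varepsilon^2w_{ij}(s)+O(\varepsilon^3),\qquad w_{ij}(s)=X_{ij}X_{ji}\frac{s_is_j}{(s_i-s_j)^2}.\]
Since $\sum_iC_{ij}=1$, we obtain
\[\Lambda(s)=\sum_je_j^2-2\varepsilon^2\sum_{i<j}w_{ij}(s)(e_i-e_j)^2+O(\varepsilon^3).\]
The functions $w_{ij}$, $i<j$, have different poles and are therefore linearly independent and non-constant. The elements $(e_i-e_j)^2$ form a basis of $\Sym^2V$. So (2) holds for small $\varepsilon\neq0$.
\end{proof}

\subsection{Linear and quadratic terms on compact surfaces}
In this subsection we are in case (A). Let $a,b$ be simple closed curves meeting once, and put $A=\rho_0(a)$ and $B=\rho_0(b)$. Every element of $\SU(n)$ is a commutator and the genus is at least two. Hence every irreducible pair in $\SU(n)^2$ occurs as $(\rho(a),\rho(b))$ for some $\rho\in\cU$. For generic $\rho_0$ we may therefore assume, for all such $a,b$, that in an eigenbasis of $A$:
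\begin{itemize}
\item the powers of $A$ are Zariski dense in $T_\C$;
\item $B$ satisfies Lemma \ref{lem:matrix};
\item the commutator $H=ABA^{-1}B^{-1}$ satisfies $\tr H^{-1}\neq n$.
\end{itemize}

For genus at least three and $d=0$, the next lemma also follows from the infinitesimal simple length rigidity of \cite{BCL}.

\begin{lemma}\label{lem:span}
The spaces $E_c$ span $E$. In particular $\fg_1=E$.
\end{lemma}

\begin{proof}
Consider a first order deformation of $\rho_0$ under which the eigenvalues of all essential curves are stationary. We show that it is an infinitesimal conjugation.

First let $a,b$ be as above. After subtracting a conjugation we have $\dot A=0$. The curves $ba^l$, $l\in\Z$, are essential, so the characteristic polynomial of $BA^l$ is stationary. By density the same is true of $Bs$ for all $s\in T_\C$. By Lemma \ref{lem:matrix}(1), the deformation is a conjugation on the subgroup generated by $a$ and $b$.

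Now choose standard generators $a_i,b_i$ of $\pi_1(S)$. Each pair generates the fundamental group of a one-holed torus $S_i$, these tori meet only at the base point, and $a_ia_j$ is an essential curve for $i\neq j$. On $\pi_1(S_i)$ the deformation is conjugation by some $w_i\in\mathfrak{sl}(n,\C)$. Dehn twists in $S_i$ take $a_i$ to the loops $a_i(b_ia_i^l)^k$, $k,l\in\Z$. Let $\mathcal X_i$ be the linear span of their images under $\rho_0$ in the space of $n\times n$ matrices. The product of such a loop in $S_i$ and such a loop in $S_j$ is again essential, so its trace is stationary. This means
\begin{equation}\label{eq:beta}
\tr\big(X[w_j-w_i,Y]\big)=0\qquad\text{for all }X\in\mathcal X_i,\ Y\in\mathcal X_j.
\end{equation}

We estimate the size of $\mathcal X_i$, dropping the index. Suppose that $\tr(U(BA^l)^k)=0$ for all $k,l$. Then the variation $\dot B=UB$ satisfies the hypothesis of Lemma \ref{lem:matrix}(1). So such $U$ form a space of dimension at most $n-1$, and $\mathcal X$ has codimension at most $n-1$.

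The commutator of $X=A(BA^l)^k$ and $BA^l$ equals $H$. Hence $H^{-1}X$ is conjugate to $X$, and $\tr(H^{-1}X)=\tr X$ on $\mathcal X$. As $\tr H^{-1}\neq n$, the identity is not in $\mathcal X$. Thus $\mathcal X+\C\,\mathrm{Id}$ has codimension at most $n-2$.

Equation \eqref{eq:beta} also holds for $X=\mathrm{Id}$. Consequently $\operatorname{ad}(w_j-w_i)$ has rank at most $(n-2)+(n-1)$. For a non-scalar matrix this rank is at least $2n-2$. So all $w_i$ are equal.
\end{proof}

\begin{lemma}\label{lem:sp}
We have $\fg_2=\Sym^2E$.
\end{lemma}

\begin{proof}
Let $a$ be essential and let $b$ meet it once. The curve $ba^l$ also meets $a$ once. By \eqref{eq:bracket},
\[\{q_a,\{q_a,q_{ba^l}\}\}=\sum_j\Big(\sum_iC_{ij}(A^l)\,d\theta^a_i\Big)^2.\]
This is the image of $\Lambda(A^l)$ under $e_i\mapsto d\theta^a_i$. The powers of $A$ are Zariski dense in $T_\C$, so Lemma \ref{lem:matrix}(2) gives $\Sym^2E_a\subset\fg_2$.

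Consider the graph whose vertices are the non-zero elements of $\bigcup_cE_c$, where $u$ and $u'$ are joined if $\{u,u'\}\neq0$. If $a$ and $b$ meet once, the bracket pairs $E_a$ and $E_b$ perfectly, by Lemma \ref{lem:matrix}(3). Any two essential curves are connected by a chain in which consecutive curves meet once \cite[Section 4.1]{FM}. Hence the graph is connected.

All squares of vertices lie in $\fg_2$. If $u'$ and $u''$ are joined, then $\{u'^2,u''^2\}=4\{u',u''\}u'u''$ shows that $u'u''\in\fg_2$. If in addition $uu'\in\fg_2$, then
\[\{uu',u''^2\}=2\{u',u''\}\,uu''+2\{u,u''\}\,u'u''\]
shows that $uu''\in\fg_2$. By induction along paths, the product of any two vertices lies in $\fg_2$. The vertices span $E$ by Lemma \ref{lem:span}.
\end{proof}

\subsection{Linear and quadratic terms on the 4-punctured sphere}
In case (B), let $M_1,\dots,M_4$ be the local monodromies. Put $X=\tr M_1M_2$, $Y=\tr M_2M_3$ and $Z=\tr M_1M_3$. Then $\MB$ is an open subset of Fricke's cubic surface \cite{Go3}
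\begin{equation}\label{eq:fricke}
X^2+Y^2+Z^2+XYZ=c_1X+c_2Y+c_3Z+c_0,
\end{equation}
where the $c_i$ are constants and $c_0=4-\sum s_j^2-s_1s_2s_3s_4$. Let $a$ and $b$ be the essential curves with traces $X$ and $Y$. At a generic point $dX$ and $dY$ form a basis of $E$. So $\fg_1=E$, and $q_a$, $q_b$ and $\{q_a,q_b\}$ span $\fg_2=\Sym^2E$.

\subsection{Higher order terms}
The first part of the following argument is Cartan's \cite{Ca}.

\begin{proof}[Proof of Proposition \ref{pro:dense}]
The symplectic Lie algebra $\fg_2=\Sym^2E$ acts irreducibly on each $\Sym^kE$. So $\fg_k$ is either zero or everything. Suppose that $\fg_k\neq0$ for some $k\geq3$. Taking brackets with $\fg_1$ gives $\fg_3=\Sym^3E$. Since $\{\Sym^3E,\Sym^lE\}\neq0$ for $l\geq1$, the proposition follows by induction.

Otherwise $\fg$ is finite dimensional, and we derive a contradiction. Let $a,b$ be as above. Let $\lambda(z)$ be the value of $\theta^b_j$ on the image of $\rho_0$ under the flow of $\theta^a_v$ for complex time $z$. The iterated brackets of $\theta^a_v$ with $\theta^b_j$ span a finite dimensional space. So $\lambda$ satisfies a linear differential equation with constant coefficients, and is entire. By Section \ref{ssec:twist}, $e^{i\lambda(z)}$ is an eigenvalue of a matrix in $\SL(n,\C)$ of norm $O(e^{C|z|})$. Thus $|\operatorname{Im}\lambda(z)|=O(1+|z|)$, and $\lambda$ is an affine function of $z$.

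In case (A) this holds for all $v$ and $j$. So the logarithms of the eigenvalues of $Bs$ are affine in $\log s$. By \eqref{eq:bracket} the $C_{ij}(s)$ are then constant, which contradicts Lemma \ref{lem:matrix}(2).

In case (B) the complex flow of $\theta^a_v$ covers the level set of $X$ through $\rho_0$, a smooth conic isomorphic to $\C^*$. Along the flow $Y=2\cos\lambda(z)$ with $\lambda$ affine and non-constant. So the critical values of $Y$ on the conic are $\pm2$. On the other hand, they are the roots of the discriminant of \eqref{eq:fricke} with respect to $Z$, which is
\[(X^2-4)Y^2+(4c_2-2c_3X)Y+c_3^2-4X^2+4c_1X+4c_0.\]
This must equal $(X^2-4)(Y^2-4)$ at the generic value $X=X(\rho_0)$, and hence for all $X$. We obtain $c_1=c_2=c_3=0$ and $c_0=4$. Then $\sigma:=\sum s_j^2$ equals $-s_1s_2s_3s_4$, so $\sigma\leq(\sigma/4)^2$. As $\sigma<16$, this forces $\sigma=0$. That is, all $\alpha_j=\frac14$, which was excluded.
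\end{proof}

\section{Differential equations on the character variety}\label{sec:equations}

Fix a dense affine Zariski open set $M^\circ\subset\MB$ and regular functions $f_1,\dots,f_{2m}$ which are local coordinates everywhere on $M^\circ$.

\begin{definition}
A Lagrangian pair $(x,y)$ consists of two germs, at the same point of $M^\circ$, of holomorphic submersions to $\C^m$ with $\{x_i,x_j\}=\{y_i,y_j\}=0$. A differential polynomial $P[x,y]$ is a polynomial in the $x_i$, the $y_i$ and their partial derivatives with respect to $f_1,\dots,f_{2m}$, whose coefficients are regular functions on $M^\circ$. It is trivial if it vanishes on every Lagrangian pair.
\end{definition}

By (iii) in Section \ref{ssec:coord}, $(x_\tau,\bar x_\sigma)$ is a Lagrangian pair at a general point of $\cU$, for all $\tau,\sigma\in\cT^\circ$. The aim of this section is the following.

\begin{theorem}\label{thm:main}
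For very general $\tau$, every differential polynomial $P$ with $P[x_\tau,\bar x_\tau]=0$ is trivial.
\end{theorem}

\subsection{Setup}
By the Darboux--Carath\'eodory theorem, two germs of submersions to $\C^m$ with commuting components differ by a local symplectomorphism and a translation. So the $\ell$-jets of Lagrangian pairs form a holomorphic fibre bundle $\cL^\ell\to M^\circ$ with connected homogeneous fibres. Differential polynomials of order at most $\ell$ are holomorphic functions on the connected manifold $\cL^\ell$.

The space of differential polynomials has countable dimension. It therefore suffices to fix differential polynomials $\mu_1,\dots,\mu_r$ which are linearly independent on $\cL^\ell$, and to prove that the functions $\mu_i[x_\tau,\bar x_\tau]$ are linearly independent for all $\tau$ outside a proper real analytic subset.

Consider the determinant
\[\det\big(\mu_i[x_\tau,\bar x_\sigma](\rho_j)\big)_{1\leq i,j\leq r}.\]
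By (i) it is meromorphic in $(\tau,\sigma,\rho_1,\dots,\rho_r)$ near $\cT\times\overline\cT\times\cU^r$, where $\overline\cT$ has the conjugate complex structure. If it is not identically zero, then for general $\rho_j\in\cU$ it is a non-zero meromorphic function on $\cT\times\overline\cT$. The diagonal is a real form of $\cT\times\overline\cT$. So the zeros and poles meet it in a proper real analytic subset, and we are done.

\emph{For the rest of this section we assume that the determinant vanishes identically.} Fix $\tau,\sigma\in\cT^\circ$ and put $x=x_\tau$ and $y=\bar x_\sigma$. By (ii), the functions
\begin{equation}\label{eq:dep}
\mu_1[x\circ\gamma,y\circ\gamma'],\ \dots,\ \mu_r[x\circ\gamma,y\circ\gamma']
\end{equation}
are linearly dependent for all $\gamma,\gamma'\in\Gamma$. We also fix a generic point $\rho_0\in\cU\cap M^\circ$ at which $x$ and $y$ are holomorphic submersions.

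We will test linear dependence at a single point. Finitely many analytic functions on a connected set are linearly dependent if and only if all maximal minors of the matrix of their Taylor coefficients at one point vanish.

\subsection{From Dehn twists to flows}
Let $O\subset\cU\cap M^\circ$ be a small connected neighbourhood of $\rho_0$. We call a pair $(\varphi,\varphi')$ of real analytic symplectic embeddings $O\to\cU$ \emph{degenerate} if the functions
\[\mu_i[x\circ\gamma\circ\varphi,\ y\circ\gamma'\circ\varphi'],\qquad i=1,\dots,r,\]
are linearly dependent for all $\gamma,\gamma'\in\Gamma$. By \eqref{eq:dep} the pair $(\mathrm{id},\mathrm{id})$ is degenerate.

\begin{lemma}\label{lem:kronecker}
Let $(\varphi,\varphi')$ be degenerate, and let $c$ be an essential curve such that $\theta^c$ is defined on $\varphi(O)$. Let $F$ be the time one flow of $\theta^c_v+\nu Q^c$, where $v$ and $\nu$ are real. Then $(F\circ\varphi,\varphi')$ is degenerate. The same holds with the roles of $\varphi$ and $\varphi'$ exchanged.
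\end{lemma}

\begin{proof}
Choose $N>0$ with $D_c^N\in\Gamma$. The map $\theta^c$ to the Lie algebra of $T$ is a submersion at generic points, by Lemma \ref{lem:matrix}(3) in case (A), and because $dX\neq0$ in case (B). So we can choose $\rho'\in O$ such that, for $\rho_1=\varphi(\rho')$, the element $\exp(iN\theta^c(\rho_1))$ generates a dense subgroup of $T$. For $s\in T$ and $\nu\in\R$ define
\[F_{s,\nu}(\rho)=s\,\exp\big(i\nu(\theta^c(\rho)-\theta^c(\rho_1))\big)\cdot\rho.\]
The map $F$ is of this form. By \eqref{eq:dehn} we have $D_c^k=F_{s_k,k}$ with $s_k=\exp(ik\theta^c(\rho_1))$. Moreover $F_{s,\nu}(\rho_1)=s\cdot\rho_1$, and each finite jet of $F_{s,\nu}$ at $\rho_1$ is polynomial in $\nu$ and analytic in $s$.

Fix $\gamma,\gamma'\in\Gamma$ and $s_*\in T$. Write $x\circ\gamma$ near $s_*\cdot\rho_1$, and $y\circ\gamma'$ near $\varphi'(\rho')$, as quotients of analytic functions. For $s$ in a neighbourhood $T'$ of $s_*$, multiply the functions
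\[\mu_i[x\circ\gamma\circ F_{s,\nu}\circ\varphi,\ y\circ\gamma'\circ\varphi']\]
by a fixed high power of the pulled back denominators. They become analytic near $\rho'$. Every maximal minor of their Taylor coefficients at $\rho'$ has the form
\[W(s,\nu)=\sum_{e=0}^{e_0}W_e(s)\,\nu^e\]
with $W_e$ continuous on $T'$.

For $k\in N\Z$ we have $\gamma D_c^k\in\Gamma$. So $W(s_k,k)=0$ whenever $k\in N\Z$ and $s_k\in T'$. Every $s\in T'$ is a limit of such $s_k$ with $k\to\infty$. Dividing by $k^{e_0}$ gives $W_{e_0}=0$ on $T'$, and by induction $W=0$. Hence the functions are linearly dependent for $s=s_*$ and every $\nu$. The second statement is proved in the same way.
\end{proof}

\subsection{From flows to all symplectic maps}
Let $\widehat O\subset M^\circ$ be a Darboux ball around $\rho_0$ on which $x$ and $y$ are holomorphic submersions.

\begin{lemma}\label{lem:all}
For all germs $\varphi,\varphi'$ at $\rho_0$ of holomorphic symplectic maps to $\widehat O$, the functions $\mu_i[x\circ\varphi,y\circ\varphi']$ are linearly dependent.
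\end{lemma}

\begin{proof}
Let $J^k$ be the connected complex manifold of $k$-jets of such germs. Each maximal minor of the Taylor coefficients at $\rho_0$ is a holomorphic function $W$ on $J^k\times J^k$, for some $k$.

A function germ $h$ at $\rho_0$ defines a holomorphic vector field $\hat h$ on $J^k$ near the identity, by composing on the left with its Hamiltonian flow. The map $h\mapsto\hat h$ respects brackets up to sign, and the value of $\hat h$ at the identity is the $k$-jet of the Hamiltonian vector field. By Proposition \ref{pro:dense}, the fields $\hat h$ with $h\in\fg$ span the tangent space of $J^k$ at the identity.

Fix two finite sequences of generators $\theta^c_v$, with $v$ real, and $Q^c$. Let $\varphi$ and $\varphi'$ be the compositions of their flows for small real times. If $O$ and the times are small enough, repeated use of Lemma \ref{lem:kronecker} shows that $(\varphi,\varphi')$ is degenerate. So $W$ vanishes on the jets of $(\varphi,\varphi')$. Differentiating with respect to the times, we see that all iterated derivatives of $W$ along the generators, in either factor, vanish at $(\mathrm{id},\mathrm{id})$. The same then holds for all iterated derivatives along elements of $\fg$. These span the tangent space, so the Taylor series of $W$ is zero. Hence $W=0$.
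\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We construct a pair which contradicts Lemma \ref{lem:all}. Since the $\mu_i$ are linearly independent on $\cL^\ell$, the function $\det(\mu_i(z_j))$ is not identically zero on the connected manifold $(\cL^\ell)^r$. So there are distinct points $\rho_1,\dots,\rho_r$ in a smaller ball $\widehat O'\Subset\widehat O$ around $\rho_0$ such that it is not identically zero on the product of the fibres $\cL^\ell_{\rho_j}$.

Let $h,h'$ be small polynomials of a fixed large degree in the Darboux coordinates, with time one flows $\varphi_h,\varphi_{h'}\colon\widehat O'\to\widehat O$. Consider the map which sends $(h,h')$ to the $\ell$-jets of $(x\circ\varphi_h,y\circ\varphi_{h'})$ at $\rho_1,\dots,\rho_r$. Each tangent vector to $\cL^\ell_{\rho_j}$ at the jet of $(x,y)$ is the jet of $(\{h,x\},\{h',y\})$ for some germs $h,h'$, again by the Darboux--Carath\'eodory theorem. Finite jets of polynomials at distinct points can be prescribed independently. So our map is a submersion at $(0,0)$, and its image contains an open subset of $\prod_j\cL^\ell_{\rho_j}$.

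Hence the determinant is non-zero for some $(h,h')$. The functions $\mu_i[x\circ\varphi_h,y\circ\varphi_{h'}]$ are then linearly independent on $\widehat O'$, and so are their germs at $\rho_0$. This is the required contradiction.
\end{proof}

\begin{remark}\label{rem:coord}
Theorem \ref{thm:main} holds for every choice of algebraic coordinates on $\cN_\tau$. Indeed, the differential polynomials of order at most $\ell$ modulo the trivial ones form a finitely generated domain. The theorem says that its image under evaluation has the same transcendence degree. The transcendence degree of the image does not change under an algebraic change of coordinates.
\end{remark}

\section{The hyper-K\"ahler metric and the non-abelian Hodge correspondence}\label{sec:metric}

From now on $\Sigma$ is a surface for which Theorem \ref{thm:main} holds.

\subsection{The locus of vanishing Higgs fields}\label{ssec:zero}
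We call a Lagrangian pair \emph{transverse} if $\det(\{x_i,y_j\})\neq0$. Then $(x,y)$ is a chart of $\MB$, in which
\begin{equation}\label{eq:K}
\Omega=i\sum_{j,k}K_{x_jy_k}\,dx_j\wedge dy_k
\end{equation}
for a holomorphic function $K$. For the pair $(x_\tau,\bar x_\tau)$ the inverse of this chart is the complexification of $\psi$, and $K$ is a K\"ahler potential of the Narasimhan--Seshadri metric. In the same way every adapted map gives a transverse pair.

The matrix $(K_{x_jy_k})$ is, up to a constant and transposition, the inverse of $(\{x_j,y_k\})$. The vector fields $\partial/\partial x_j$ and $\partial/\partial y_k$ are combinations of the Hamiltonian vector fields of the $y_k$ and $x_j$, with the entries of this inverse as coefficients. Hence all $K_{\beta\bar\beta'}$, and all derivatives of trace functions with respect to $(x,y)$, are differential polynomials divided by a power of $\det(\{x_j,y_k\})$. By Theorem \ref{thm:main} we obtain:
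\begin{itemize}
\item[($*$)] \emph{Every polynomial relation between $x$, $\bar x$, the $K_{\beta\bar\beta'}$, and the derivatives of trace functions composed with $\psi$, holds for every transverse Lagrangian pair, with $y$ in place of $\bar x$.}
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:NAH} (1) and (2), and of the first claim of Theorem \ref{thm:metric}]
Part (1) follows from ($*$), since $\psi$ is itself adapted.

Let $K(x,y)$ be any holomorphic germ with $\det(K_{x_jy_k})\neq0$. By Darboux's theorem the right hand side of \eqref{eq:K} is the pull-back of $\Omega$ under a local biholomorphism. So $K$ comes from a transverse pair. The values of $x$, $y$ and finitely many $K_{\beta\bar\beta'}$ on transverse pairs thus fill an open set, and satisfy no non-zero polynomial relation. By ($*$) they are algebraically independent for the Narasimhan--Seshadri metric.

For (2), take a point where $df\neq0$. Every function germ close to $f$ there is of the form $f\circ\varphi$ with $\varphi$ symplectic. Composing a transverse pair with symplectic maps and translations gives transverse pairs. So the values of $x$, $y$, $f$ and finitely many derivatives of $f$ again fill an open set.
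\end{proof}

\subsection{Expansion in the Higgs field}\label{ssec:expansion}
Let $K$ be a real analytic K\"ahler potential. By \cite{Fe,Ka}, a neighbourhood of the zero section of the cotangent bundle carries a circle invariant hyper-K\"ahler metric $g_K$. It restricts to the given K\"ahler metric, and its holomorphic symplectic form is a fixed multiple of the canonical one. We recall why it is determined by $K$.

Choose a circle invariant K\"ahler potential $\cK=\sum_{e\geq0}\cK_e$, where $\cK_e$ has bidegree $(e,e)$ in $(\xi,\bar\xi)$ and $\cK_0=K$. After a constant rescaling of $\xi$, the identity $J^2=-1$ contains the equations
\[\sum_i\big(\cK_{x_i\bar x_j}\cK_{\xi_i\bar\xi_l}-\cK_{\xi_i\bar x_j}\cK_{x_i\bar\xi_l}\big)=\delta_{jl}.\]
Their part of bidegree $(e-1,e-1)$ reads
\begin{multline}\label{eq:recursion}
\sum_iK_{x_i\bar x_j}(\cK_e)_{\xi_i\bar\xi_l}=\delta_{e1}\delta_{jl}\\
-\sum_{a=1}^{e-1}\sum_i\Big((\cK_a)_{x_i\bar x_j}(\cK_{e-a})_{\xi_i\bar\xi_l}-(\cK_a)_{\xi_i\bar x_j}(\cK_{e-a})_{x_i\bar\xi_l}\Big).
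\end{multline}
This determines $\cK_e$ recursively. We call an expression \emph{universal} if it is a polynomial in the $K_{\beta\bar\beta'}$ and $\det(K_{x_i\bar x_j})^{-1}$ whose coefficients do not depend on $K$. By \eqref{eq:recursion}, all Taylor coefficients in $(\xi,\bar\xi)$ of the components of $g_K$ and of $J$ are universal. The same argument shows that Hitchin's metric equals $g_K$ near $\cN$, for $K$ the Narasimhan--Seshadri potential.

\begin{proof}[End of the proof of Theorem \ref{thm:metric}]
Take an algebraic differential equation for Hitchin's metric and expand it in $(\xi,\bar\xi)$. Each coefficient is a polynomial in $x$, $\bar x$ and universal expressions, and it vanishes for the Narasimhan--Seshadri potential. By the first claim of the theorem it vanishes for every $K$. So the equation holds for every $g_K$. The converse is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NAH} (3)]
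Let $\psi'$ be adapted, and let $K$ be a potential of $\psi'^*\Omega$. Along the zero section, $J$ maps the tangent space of the zero section isomorphically to the fibre directions, and the inverse map has universal coefficients. So the zero section is totally real and of maximal dimension for $J$, which gives the existence and uniqueness of $\Psi'$.

Let $f$ be a trace function and $F=f\circ\Psi'$. Near the zero section, the equation $dF\circ J=i\,dF$ expresses the derivatives of $F$ with respect to $(\xi,\bar\xi)$ linearly through those with respect to $(x,\bar x)$. The coefficients are power series in $(\xi,\bar\xi)$ with universal coefficients. By induction, each Taylor coefficient of $F$ in $(\xi,\bar\xi)$ is a universal linear combination of derivatives of $f\circ\psi'$.

The same holds for $\bar F$, which is holomorphic for $-J$. Its restriction to the zero section is again a trace function composed with $\psi'$, because $\overline{\tr\rho(b)}=\tr\rho(b^{-1})$ on $\cU$.

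Expanding an algebraic differential equation for $\Psi$ in $(\xi,\bar\xi)$ therefore gives relations to which ($*$) applies. They hold for every adapted $\psi'$, and so the equation holds for $\Psi'$. The converse is clear.
\end{proof}

\subsection{Curvature}
We restate Theorem \ref{thm:curv} before proving it.

\begin{theorem*}
The functions $R_j=|\nabla_g^j\Rm|^2$, $j\geq0$, are algebraically independent on every open subset of $\MH$. There is no real analytic chart in which all coefficients of $g$ are differentially algebraic.
\end{theorem*}

\begin{proof}
A polynomial relation between the $R_j$ on an open set holds on all of $\MH$ by analyticity, and hence on $\cN$. There $R_j$ is given by a universal expression $R_j[K]$. By Theorem \ref{thm:metric} the relation holds between the $R_j[K]$ for every potential $K$. We evaluate it at $x=0$ for
\[K=|x|^2+\sum_{j}u_j\operatorname{Re}\big(x_1^{j+2}\bar x_1^2\big),\]
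where finitely many real parameters $u_j$ are non-zero.

The recursion \eqref{eq:recursion} is invariant under $\cK\mapsto\varepsilon^{-2}\cK(\varepsilon x,\varepsilon\xi)$. Give $u_j$ the weight $j+2$. It follows that the components of $\nabla_g^j\Rm$ at the origin are weighted homogeneous polynomials of weight $j+2$. So $R_j[K](0)$ is a polynomial in $u_0,\dots,u_j$ only.

The zero section is the fixed set of the circle action, and is therefore totally geodesic. Hence $R_j[K](0)$ is bounded below by the corresponding quantity of the K\"ahler metric with potential $K$. The component $\nabla_1^j\Rm_{1\bar11\bar1}$ of that metric at $0$ is a non-zero multiple of $u_j$ plus a polynomial in $u_0,\dots,u_{j-1}$. Thus $R_j[K](0)$ is unbounded in $u_j$ for any fixed real $u_0,\dots,u_{j-1}$. By induction on $j$, the polynomials $R_0[K](0),\dots,R_j[K](0)$ are algebraically independent, and the relation is zero.

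In any chart, all $R_j$ lie in the field generated by the coefficients of $g$ and their derivatives. So this field has infinite transcendence degree.
\end{proof}

\begin{remark}
In algebraic coordinates one can exclude a much larger class of formulas, by a count as in \cite{Os}. By Theorem \ref{thm:metric}, the derivatives of order at most $k$ of the coefficients of $g$ generate a field of transcendence degree at least $\mathrm{const}\cdot k^{2m}$. For a finite composition of differentially algebraic functions and of \emph{arbitrary} analytic functions of fewer than $2m$ variables, this degree is $O(k^{2m-1})$. So allowing finitely many functions of one variable, such as the Gamma function or the Riemann zeta function, does not give a formula either.
\end{remark}

\begin{remark}
Fix $t\in(0,\tfrac14)$ and very general punctures in the setting of \cite{HHT}. Each Taylor coefficient of the metric with respect to the weight is differentially algebraic, but by Theorem \ref{thm:curv} the metric itself is not. So the expansion of \cite{HHT} cannot be summed in closed form.
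\end{remark}

\section{Gravitational instantons and K3 surfaces}\label{sec:K3}

We use three known results.
\begin{itemize}
\item[(a)] In case (B), for weights such that every semistable Higgs bundle is stable, $(\MH,g)$ is an ALG gravitational instanton of type $D_4$. It converges exponentially fast to its flat model, so in particular it has order $2$ \cite{FMSW}.
\item[(b)] Every ALG gravitational instanton of order $2$ is a smooth pointed limit of rescaled Ricci-flat K\"ahler metrics on K3 surfaces. This is the gluing construction of Chen, Viaclovsky and Zhang in \cite{CVZ2}. For isotrivial instantons, such as those in (a), it goes back to \cite{CVZ1}.
\item[(c)] The moduli space of Ricci-flat K\"ahler metrics of unit volume on the K3 surface is connected. Locally it is parametrized by real analytic families of real analytic metrics \cite[Chapter 12]{Be}.
\end{itemize}
As before, very general means outside a countable union of nowhere dense real analytic subsets of the moduli space.

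\begin{proof}[Proof of Theorem \ref{thm:K3}]
Fix $j$ and $e$, and let $\mu_1,\dots,\mu_r$ be the monomials of degree at most $e$ in $R_0,\dots,R_j$. On a Riemannian manifold they are linearly independent if and only if
\begin{equation}\label{eq:det}
\det\big(\mu_i(q_l)\big)\neq0\quad\text{for some points }q_1,\dots,q_r.
\end{equation}
Rescaling the metric multiplies each $\mu_i$ by a non-zero constant, and so preserves this condition.

Choose weights as in (a) and very general punctures. By Theorem \ref{thm:curv}, condition \eqref{eq:det} holds for this ALG metric. The condition is open under smooth convergence on compact sets. By (b) it holds for some K3 metric.

In each analytic family in (c), the set where \eqref{eq:det} fails is the common zero set of real analytic functions of the parameters. Since the moduli space is connected and this set is not all of it, it is nowhere dense. Outside the union of these sets over all $j$ and $e$, the $R_j$ are algebraically independent. By analyticity of the metric they remain so on every open subset. The second claim follows as in the proof of Theorem \ref{thm:curv}.
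\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} M. F. Atiyah, R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983).
\bibitem{Be} A. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem{BG} I. Biswas, K. Guruprasad, \emph{Principal bundles on open surfaces and invariant functions on Lie groups}, Internat. J. Math. 4 (1993).
\bibitem{BCL} M. Bridgeman, R. Canary, F. Labourie, \emph{Simple length rigidity for Hitchin representations}, Adv. Math. 360 (2020).
\bibitem{CL} S. Cantat, F. Loray, \emph{Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation}, Ann. Inst. Fourier 59 (2009).
\bibitem{Ca} \'E. Cartan, \emph{Les groupes de transformations continus, infinis, simples}, Ann. Sci. \'Ecole Norm. Sup. 26 (1909).
\bibitem{CVZ1} G. Chen, J. Viaclovsky, R. Zhang, \emph{Collapsing Ricci-flat metrics on elliptic K3 surfaces}, Comm. Anal. Geom. 28 (2020).
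\bibitem{CVZ2} G. Chen, J. Viaclovsky, R. Zhang, \emph{Torelli-type theorems for gravitational instantons with quadratic volume growth}, Duke Math. J. 173 (2024).
\bibitem{Co} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).
\bibitem{Do} S. K. Donaldson, \emph{Twisted harmonic maps and the self-duality equations}, Proc. London Math. Soc. 55 (1987).
\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.
\bibitem{Fe} B. Feix, \emph{Hyperk\"ahler metrics on cotangent bundles}, J. Reine Angew. Math. 532 (2001).
\bibitem{FMSW} L. Fredrickson, R. Mazzeo, J. Swoboda, H. Wei\ss, \emph{Asymptotic geometry of the moduli space of parabolic $SL(2,\C)$-Higgs bundles}, J. London Math. Soc. 106 (2022).
\bibitem{FY} L. Fredrickson, A. Yae, \emph{Hyperk\"ahler degenerations from parabolic $\SL(2,\C)$-Higgs bundles moduli spaces on the punctured sphere to hyperpolygon spaces}, arXiv:2601.10656.
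\bibitem{GMN} D. Gaiotto, G. Moore, A. Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. 234 (2013).
\bibitem{Go1} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).
\bibitem{Go2} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).
\bibitem{Go3} W. Goldman, \emph{Trace coordinates on Fricke spaces of some simple hyperbolic surfaces}, Handbook of Teichm\"uller theory II, EMS, 2009.
\bibitem{GX} W. Goldman, E. Xia, \emph{Ergodicity of mapping class group actions on $\SU(2)$-character varieties}, Geometry, rigidity, and group actions, University of Chicago Press, 2011.
\bibitem{HHM} L. Heller, S. Heller, C. Meneses, \emph{Semiclassical limits of strongly parabolic Higgs bundles and hyperpolygon spaces}, arXiv:2512.24236.
\bibitem{HHT} L. Heller, S. Heller, M. Traizet, \emph{Loop group methods for the non-abelian Hodge correspondence on a 4-punctured sphere}, arXiv:2205.12106.
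\bibitem{Hi} N. J. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).
\bibitem{Ho} O. H\"older, \emph{\"Uber die Eigenschaft der Gammafunction keiner algebraischen Differentialgleichung zu gen\"ugen}, Math. Ann. 28 (1887).
\bibitem{Hu} P. Huang, \emph{Non-algebraicity of Deligne--Hitchin twistor spaces}, arXiv:2609.27699.
\bibitem{KTZ} S. Kachru, A. Tripathy, M. Zimet, \emph{K3 metrics}, arXiv:1810.10540.
\bibitem{Ka} D. Kaledin, \emph{A canonical hyperk\"ahler metric on the total space of a cotangent bundle}, Quaternionic structures in mathematics and physics (Rome, 1999), World Scientific, 2001.
\bibitem{Ko} H. Konno, \emph{Construction of the moduli space of stable parabolic Higgs bundles on a Riemann surface}, J. Math. Soc. Japan 45 (1993).
\bibitem{Lo} R. Loewy, \emph{Principal minors and diagonal similarity of matrices}, Linear Algebra Appl. 78 (1986).
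\bibitem{MS} V. B. Mehta, C. S. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. 248 (1980).
\bibitem{NS} M. S. Narasimhan, C. S. Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. 82 (1965).
\bibitem{Os} A. Ostrowski, \emph{\"Uber Dirichletsche Reihen und algebraische Differentialgleichungen}, Math. Z. 8 (1920).
\bibitem{PX} D. Pickrell, E. Xia, \emph{Ergodicity of mapping class group actions on representation varieties, I. Closed surfaces}, Comment. Math. Helv. 77 (2002).
\bibitem{Si1} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).
\bibitem{Si2} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES 79 (1994).
\end{thebibliography}

\end{document}
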